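\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\ez}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\la}{\lessapprox}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\ch}{\operatorname{ch}}

\begin{document}

\title[Sharp exponents for bi-parameter singular integrals]{The sharp $A_p$ exponents of the double Hilbert transform and the $A_2$ theorem for Journ\'e operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
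The optimal power of the rectangular $A_p$ characteristic in the weighted norm of the double Hilbert transform is found for every $1<p<\infty$. It is $1+\frac1{2p(p-1)}$ for $p\ge2$ and $\frac1{p-1}+\frac1{2p'}$ for $p\le 2$. For $p\neq2$ these values are smaller than those given by extrapolation. For $p=2$ the optimal power $5/4$ is obtained, up to logarithms, for every bi-parameter Calder\'on--Zygmund operator in the plane, with no cancellation hypothesis.
\end{abstract}
\maketitle

\section{Introduction}

The weights suited to the basis of axis-parallel rectangles are well understood qualitatively. Grafakos, Liu, P\'erez and Torres \cite{GLPT} showed that the rectangular $A_{\vec P}$ condition characterizes the boundedness of the multilinear strong maximal function. The same weights govern product singular integrals, both linear \cite{F,HPW} and multilinear \cite{LMV}. Much less is known about the size of the constants, even for linear operators in the plane. For $1<p<\infty$ put
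$$[w]_{A_p}=\sup_R\ \av w_R\,\av{w^{1-p'}}_R^{\,p-1},$$
where $R\subset\mathbb R^2$ runs over the axis-parallel rectangles and $\av\cdot_R$ is the Lebesgue average.

For cubes the corresponding questions were answered by Buckley \cite{Bu} for the maximal function, by Petermichl \cite{P2} for the Hilbert transform, and by Hyt\"onen \cite{Hy} for all Calder\'on--Zygmund operators. The optimal power for singular integrals is $\max\{1,\frac1{p-1}\}$, and it follows from the case $p=2$ by extrapolation \cite{DGPP}.

Sharp weighted inequalities in several parameters were first studied by Fefferman and Pipher \cite{FP}. For the double Hilbert transform $H_1H_2$, working in one variable at a time doubles the power $\max\{1,\frac1{p-1}\}$. To our knowledge the literature contains nothing better, and for operators that are not tensor products the known arguments lose more; see Barron and Pipher \cite{BP}. Domination by the usual sparse forms fails for the strong maximal function \cite{BCOR} and for $H_1H_2$ \cite{Hu}. The closest recent results concern the strong maximal function, for which the problem was posed in \cite{LPR}. Lerner \cite{L2} showed that its linear $A_2$ bound fails by at least a power of a logarithm, and Ombrosi and Rey \cite{OR} lowered its planar $A_2$ exponent from $2$ to $7/4$.

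We prove three results.

1. An upper bound for $H_1H_2$ on $L^p(w)$ for every $1<p<\infty$, with an exponent $\alpha(p)$ that cannot be obtained by extrapolating from $p=2$. This is Theorem \ref{Ap}.

2. An $A_2$ theorem, with exponent $\alpha(2)=5/4$, for the whole class of bi-parameter Calder\'on--Zygmund operators of Journ\'e \cite{J}. It covers the partial, full and mixed paraproducts. This is Theorem \ref{A2}.

3. Examples showing that none of these exponents can be lowered. This is Theorem \ref{lower}.

The idea behind the upper bounds is the following. On the family of all dyadic rectangles, the weighted Bessel inequality for Haar coefficients holds with a constant of size about $[w]_{A_p}$. The constant is much smaller on rectangles that are reached soon after a large fall in the averages of the weight. In each coordinate direction, every rectangle has this property for $w$ or for the dual weight.

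Section \ref{statements} contains the statements. Section \ref{one} collects one-parameter lemmas, and Section \ref{bessel} proves the Bessel inequalities. Theorems \ref{A2}, \ref{Ap} and \ref{lower} are proved in Sections \ref{secA2}, \ref{secAp} and \ref{seclower}, respectively.

\section{Weighted estimates for bi-parameter singular integrals}\label{statements}

\subsection{The results}
Let
$$\alpha(p)=1+\frac1{2p(p-1)}\quad(p\ge2),\qquad \alpha(p)=\frac1{p-1}+\frac1{2p'}\quad(1<p\le2).$$

\begin{theorem}\label{Ap}
For $1<p<\infty$ and $\ez>0$,
$$\|H_1H_2\|_{L^p(w)\to L^p(w)}\le C_{p,\ez}\,[w]_{A_p}^{\alpha(p)+\ez}.$$
\end{theorem}

\begin{theorem}\label{A2}
There is an absolute constant $C$ such that every bi-parameter Calder\'on--Zygmund operator $T$ on $\mathbb R\times\mathbb R$ satisfies
$$\|T\|_{L^2(w)\to L^2(w)}\le C_T\,[w]_{A_2}^{5/4}\log^C(e[w]_{A_2}).$$
\end{theorem}

\begin{theorem}\label{lower}
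For $1<p<\infty$ and $Q\ge2$ there is a weight with $[w]_{A_p}\le Q$ and
$$\|H_1H_2\|_{L^p(w)\to L^p(w)}\ge c_p\,Q^{\alpha(p)}(\log Q)^{-2}.$$
\end{theorem}

Since $\alpha(p)=\alpha(p')/(p-1)$, duality reduces Theorems \ref{Ap} and \ref{lower} to $p\ge2$. We do not determine the exact logarithmic corrections, nor the exponent for general $T$ when $p\ne2$.

\subsection{Dyadic models}
For a dyadic interval $I$ with halves $I_\pm$ let $r_I=1_{I_+}-1_{I_-}$ and $\pa\phi_I=\av{\phi r_I}_I$. For $R=I\times J$ let
$$\pa_1f_R=\av{f\,r_I(x)}_R,\qquad \pa_2f_R=\av{f\,r_J(y)}_R,\qquad \pa_{12}f_R=\av{f\,r_I(x)r_J(y)}_R .$$
Given an integer $\kappa\ge2$, let $\ch(R)$ be the set of dyadic $P\subset R$ with $|P|\ge2^{-\kappa}|R|$. A sequence $k_J\ge0$ is \emph{$A$-Carleson} if $\sum_{J\subset K}k_J|J|\le A|K|$ for all dyadic $K$.

We use Martikainen's representation theorem \cite{Ma}; see \cite{G} for the identification with Journ\'e's class and \cite{HPW} for the list of models. It writes $\av{Tf,g}$ as an average over dyadic grids of a series of model forms. The coefficients of the models of complexity $\kappa$ add up to at most $C_T2^{-\delta\kappa}$, where $\delta=\delta_T>0$. Up to exchanging $f$ with $g$ or the two variables, each model is bounded by one of
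\begin{align}
&\sum_R\frac1{|R|}\sum_{P,P'\in\ch(R)}|P||P'|\,|\pa_{12}f_P|\,|\pa_{12}g_{P'}|,\label{S}\\
&\sum_{R=I\times J}\ \sum_{I',I''}\frac{|I'||I''||J|}{|I|}\,|e^{I'I''}_J|\,|\pa_1f_{I'\times J}|\,|\pa_{12}g_{I''\times J}|,\label{PP}\\
&\sum_R|R|\,|e_R|\,|\av f_R|\,|\pa_{12}g_R|,\qquad\sum_R|R|\,|e_R|\,|\pa_1f_R|\,|\pa_2g_R|.\label{FP}
\end{align}
In \eqref{PP}, $I'$ and $I''$ run over the descendants of $I$ of two fixed orders, each at most $\kappa$, and every sequence $(|e^{I'I''}_J|^2)_J$ is $1$-Carleson. In \eqref{FP}, $\sum_{R\subset\Omega}|R||e_R|^2\le|\Omega|$ for all open $\Omega$. By dyadic $H^1$--$BMO$ duality this gives
\begin{equation}\label{H1}
\sum_R|R|\,|e_Rd_R|\ls\int\Big(\sum_R|d_R|^21_R\Big)^{1/2}.
\end{equation}
By Petermichl's representation \cite{P1}, used in each variable, $|\av{H_1H_2f,g}|$ is at most a constant times the supremum, over translated and dilated grids, of
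\begin{equation}\label{HH}
\sum_R\sum_{R'}|R|\,|\pa_{12}f_R|\,|\pa_{12}g_{R'}|,\qquad R'=I_\pm\times J_\pm .
\end{equation}

\subsection{Conventions}
From now on $p\ge2$, $b=\frac1{p-1}$ and $\si=w^{-b}$. It is enough to bound finite subsums of the models for real step functions $f,g$. Replacing $w$ by its averages over a fine grid preserves $\|f\|_{L^p(w)}$, and increases neither $\|g\|_{L^{p'}(\si)}$ nor the dyadic characteristic. After rescaling, we may therefore work in Sections \ref{one}--\ref{secAp} on $[0,1)^2$, with all functions constant on dyadic squares of some side $2^{-N}$. No constant depends on $N$. Intervals, rectangles and characteristics are dyadic, and intervals of length $2^{-N}$ are called \emph{leaves}. The letter $M$ denotes the dyadic maximal operator, over intervals or rectangles according to the context. We write $Y\la Z$ for $Y\le CL^CZ$, where $L$ is the parameter introduced next.

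\section{Some one-parameter lemmas}\label{one}

Let $\om$ be a weight with $[\om]_{A_p}\le Q$, where $Q\ge2$, and put $u_R=\av\om_R$. Then
\begin{equation}\label{basic}
u_R\le Q\exp\av{\log\om}_R\le Q\av{\om^{1/2}}_R^2,\qquad\Big(\frac{|E|}{|R|}\Big)^p\le Q\,\frac{\om(E)}{\om(R)}\quad(E\subset R).
\end{equation}
Fix $\eta=10^{-4}$ and a number $L\ge C_p(\kappa+\log Q)$ with $C_p$ large. By \eqref{basic} and Chebyshev's inequality,
\begin{equation}\label{typ}
\begin{gathered}
|\log(u_P/u_R)|\le L\ \text{ for all }P\in\ch(R),\\
\text{and disjoint $P\subset R$ violating this bound cover at most }\eta|R|/100 .
\end{gathered}
\end{equation}
The slices $\om(x,\cdot)$ and the marginals $\om^I(y)=\av{\om(\cdot,y)}_I$, $\om^J(x)=\av{\om(x,\cdot)}_J$ have characteristic at most $Q$, so \eqref{basic} and \eqref{typ} hold for them too. We often use Carleson's lemma: if $\sum_{J\subset K}k_J\le A\mu(K)$ for all $K$, then $\sum k_JX_J\le A\int\sup_JX_J1_J\,d\mu$ for $k_J,X_J\ge0$.

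In the rest of this section $\om$ is a weight on $[0,1)$. Put $\beta_J=\pa\om_J/\av\om_J$. Let $E_K$ be the union of the intervals $J$ such that $\av\om_J\le e^{-L}\av\om_{J'}$ for some $J'$ with $J\subset J'\subset K$. For a family $\mathcal J$ of intervals let
$$C(\mathcal J,\om)=1+\sup_K\frac1{\om(K)}\sum_{J\in\mathcal J,\,J\subset K}\beta_J^2\,\om(J).$$
The supremum may be restricted to $K\in\mathcal J$. Parts (a) and (b) of the next lemma go back to \cite{FKP,Bu}.

\begin{lemma}\label{L1}
\textup{(a)} The sequence $\beta_J^2$ is $2L$-Carleson.

\textup{(b)} $\sum_{J\subset K}\beta_J^2\om(J)\le2L\int_KM(\om1_K)\le8LQ\,\om(K)$.

\textup{(c)} For $H\ge1$, the terms in \textup{(b)} with $\av\om_J\le e^H\av\om_K$ add up to at most $CH\om(K)$.

\textup{(d)} $\om(E_K)\le4Qe^{-L}\om(K)$.
\end{lemma}

\begin{proof}
Passing from $J$ to its halves lowers the mean of $\log\av\om$ by at least $\beta_J^2/2$. Summing and using \eqref{basic} gives (a). Part (b) follows from Carleson's lemma, \eqref{basic} and Doob's inequality. For (c) assume $\av\om_K=1$, and let $\varphi(u)=u\log u$ for $u\le2e^H$, continued along its tangent. At the intervals in question the mean of the convex function $\varphi(\av\om)$ rises by at least $\av\om_J\beta_J^2/2$, while $\av{\varphi(\om)}_K\le H+2$. Finally, summing over the maximal intervals that form $E_K$ gives $\om(E_K)\le e^{-L}\int_KM(\om1_K)$.
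\end{proof}

For $J\subset K$, the \emph{chain} $[J,K]$ consists of the intervals between $J$ and $K$. Its \emph{oscillation} is the oscillation of $\log\av\om$ on it. It \emph{falls by $t$} if $K=[0,1)$, or if it contains $J'\subset K'$ with $\av\om_{J'}\le e^{-t}\av\om_{K'}$. We call it \emph{falling} if it falls by $L$, and \emph{flat} if its oscillation is at most $100L$.

\begin{lemma}\label{L2}
Let $\phi=\sum_{J\in\mathcal J}a_Jr_J$, $\phi^*=\sup_J|\av\phi_J|1_J$ and $\|a\|^2=\sum a_J^2\om(J)$.

\textup{(a)} $\|\phi^*\|_{L^2(\om)}^2\ls C(\mathcal J,\om)\|a\|^2$.

\textup{(b)} There is a function $\Theta$ with $\|\Theta\|_{L^2(\om)}^2\ls L\|a\|^2$ such that, on $J$, we have $|\av\phi_J-\av\phi_K|\le\Theta$ if $[J,K]$ is flat, and $|\av\phi_K|\le\Theta$ if $[J,K]$ is falling.
\end{lemma}

\begin{proof}
The functions $r_J-\beta_J1_J$ are martingale differences for $\om\,dy$. So the maximal function $m^*$ of $\sum a_J(r_J-\beta_J1_J)$ has norm at most $2\|a\|$. By duality, Carleson's lemma and Doob's inequality, $\sum|a_J\beta_J|1_J$ has norm at most $2C(\mathcal J,\om)^{1/2}\|a\|$. This proves (a).

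Let $D_n$ be the part of $\sum|a_J\beta_J|1_J$ with $e^{nL}\le\av\om_J<e^{(n+1)L}$. By Lemma \ref{L1}(c) and the same argument, $\sum_n\|D_n\|_{L^2(\om)}^2\ls L\|a\|^2$. Next let $\Xi=\sup_K|\av\phi_K|1_{E_K}$. Since $E_K$ increases with $K$, Lemma \ref{L1}(d) gives $\om(\Xi>t)\le4Qe^{-L}\om(\phi^*>t)$. Hence $\|\Xi\|_{L^2(\om)}^2\ls LQ^2e^{-L}\|a\|^2$. Take $\Theta=2m^*+102\sup_nD_n+\Xi$.
\end{proof}

The next lemma is in the spirit of local oscillation estimates \cite{L1}. Write $S\phi=(\sum_I|\pa\phi_I|^21_I)^{1/2}$.

\begin{lemma}\label{L3}
We have $|\av\phi_I|\le2|\phi|+CS\phi$ on $I$, outside a set of measure $\eta|I|/100$.
\end{lemma}

\begin{proof}
Let $t=|\av\phi_I|$. Stop the Haar series of $\phi-\av\phi_I$ on $I$ just before its square function exceeds $t/C$. The stopped sum has mean square at most $t^2/C^2$, so it exceeds $t/2$ in modulus on a proportion at most $4/C^2$ of $I$. It equals $\phi-\av\phi_I$ wherever $S\phi\le t/C$.
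\end{proof}

We say that $J$ is \emph{$k$-short} for $\om$ if some chain $[J,K]$ falls by $kL$ and has oscillation at most $(100-k)L$. Each of the following changes turns $k$-short into $(k-2)$-short:
\begin{equation}\label{stable}
\begin{gathered}
\text{replacing $J$ by $J'\subset J$, if $[J',J]$ has oscillation at most $2L$;}\\
\text{replacing $\om$ by a weight whose averages differ by factors at most $e^L$.}
\end{gathered}
\end{equation}

\section{Weighted Bessel inequalities}\label{bessel}

In this section $\om$ is again a weight on the square, and $\|\cdot\|$ is the norm of $L^2(\om)$. For a family $\cF$ of rectangles let $B(\cF)$ be the best constant in
\begin{equation}\label{B}
\sum_{P\in\cF}|P|\frac{|\pa_{12}\phi_P|^2}{u_P}\le B(\cF)\int\frac{\phi^2}\om .
\end{equation}

\begin{definition}
The rectangle $I\times J$ is \emph{vertically short} if there is $K\supset J$ such that $[J,K]$ is flat for $\om(x,\cdot)$ for a proportion at least $\eta$ of $x\in I$, and is falling for $\om(x,\cdot)$ for a proportion at least $\eta$ of $x\in I$. The two sets of $x$ may differ. \emph{Horizontally short} rectangles are defined symmetrically.
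\end{definition}

Let $\cF_0$ be the family of rectangles that are short in both directions. For $\theta\ge1$ let $\cF_\theta$ consist of the rectangles that are short in at least one direction and belong to $\ch(R)$ for some $R$ with $u_R\le\theta\av{\om^{1/2}}_R^2$.

\begin{proposition}\label{main}
We have $B(\cF)\la Q$ for every family $\cF$. Moreover,
$$B(\cF_0)\la Q^{1/2},\qquad B(\cF_\theta)\la(Q\theta)^{1/2}.$$
\end{proposition}

\subsection{An embedding}
For a function $h$ and $P=I\times J$, set $h(s,t)=\av{h\,(1+sr_I)(1+tr_J)}_P$ for $s,t\in[-1,1]$. This is affine in each variable, and at $s,t\in\{0,\pm1\}$ it gives the averages over $P$, its halves and its quarters. For the probability measure $d\nu=(1-|s|)\,ds$ we have
\begin{equation}\label{green}
\int\varphi''\,d\nu=\varphi(1)+\varphi(-1)-2\varphi(0),
\end{equation}
so that sums of such integrals over dyadic intervals telescope. We write $\iint$ for integration against $\nu\otimes\nu$, and denote partial derivatives by subscripts.

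Let $u(s,t)$ correspond to $\om$, and put $\alpha=u_s/u$, $\beta=u_t/u$. For fixed $I$ and $s$, the function $u$ comes from a convex combination of $\om^{I_+}$ and $\om^{I_-}$, which still satisfies the first inequality in \eqref{basic}. Since $\beta^2=-(\log u)_{tt}$, it follows that
\begin{equation}\label{kP}
\textstyle\iint\beta^2\ \text{ is $2L$-Carleson in $J$, for each fixed $I$.}
\end{equation}

Put $c_P=\pa_{12}\om_P/u_P$. The next proof combines the cutoff method of Gundy--Stein \cite{GS} and Merryfield \cite{Me} with a convexity property of $u^{1+\ez}$ familiar from \cite{LO}.

\begin{lemma}\label{emb}
Suppose that for each $P$ the number $X_P\ge0$ satisfies $X_P\le Y$ on a proportion at least $\eta/2$ of $P$. Then $\sum_P\om(P)c_P^2X_P^2\la Q\|Y\|^2$.
\end{lemma}

\begin{proof}
Fix an integer $m\ge2p+4$. We claim that if $E\subset\{\lambda/2<\om\le\lambda\}$, then
\begin{equation}\label{sets}
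\sum_P\om(P)c_P^2\av{1_E}_P^{m+1}\la Q\,\om(E).
\end{equation}
This implies the lemma. Indeed, if $X_P>\tau$, then by \eqref{typ} one of the sets $\{Y>\tau,\ 2^{j-1}<\om\le2^j\}$ has density at least $c/L$ in $P$. Sum \eqref{sets} over $j$ and integrate in $\tau$.

Let $\rho(s,t)$ correspond to $1_E$, and put $\ez=1/L$, $\Phi=u^{1+\ez}\rho^m$ and $\gamma=u_{st}/u-\alpha\beta$. Differentiation gives
$$(u^{1+\ez})_{sstt}=\ez(1+\ez)u^{1+\ez}\big[2\gamma^2+4\ez\alpha\beta\gamma+\ez(1+\ez)\alpha^2\beta^2\big]\ge\tfrac14\ez^2u^{1+\ez}(\gamma^2+\alpha^2\beta^2).$$
By Leibniz's rule, $\Phi_{sstt}$ equals $u^{1+\ez}\rho^{m-4}$ times a quadratic form with bounded coefficients in
$$\rho^2\gamma,\quad\rho^2\alpha\beta,\quad\rho\rho_{st},\quad\rho_s\rho_t,\quad\rho\rho_s\beta,\quad\rho\rho_t\alpha .$$
Its part without derivatives of $\rho$ is the one just computed. By \eqref{basic}, $u_P\av{1_E}_P^{p-1}\le Q\lambda$, and so $u^{1+\ez}\rho^{m-4}\ls Q\lambda^{1+\ez}$. Therefore
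$$\ez^2u^{\ez-1}u_{st}^2\rho^m\le C\Phi_{sstt}+C\ez^{-2}Q\lambda^{1+\ez}\big(\rho_{st}^2+\rho_s^2(\rho_t^2+\beta^2)+\rho_t^2\alpha^2\big).$$
Apply $\sum_P|P|\iint$. Since $\lambda\av{1_E}_P/2\le u_P$ and $u\le4u_P$, Jensen's inequality bounds the left side below by $c\ez^2\lambda^\ez$ times the sum in \eqref{sets}. By \eqref{green} the terms $\Phi_{sstt}$ telescope in both variables, and their sum is at most $CQ\lambda^{1+\ez}|E|$.

For fixed $I$, the sequence $\iint(\rho_t^2+\beta^2)$ is $CL$-Carleson in $J$, by \eqref{kP} and because $1_E$ is bounded. Also $|\rho_s|\le|\pa_1(1_E)_P|+|\pa_{12}(1_E)_P|$. Carleson's lemma and Doob's inequality in $y$, followed by Bessel's inequality, give $\sum_P|P|\iint\rho_s^2(\rho_t^2+\beta^2)\ls L|E|$. The term $\rho_t^2\alpha^2$ is symmetric, and $\sum_P|P|\rho_{st}^2\le|E|$. This proves \eqref{sets}.
\end{proof}

\subsection{Expanding the square}
By duality, $B(\cF)$ is the supremum of $\|F\|^2$ over the finite sums
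$$F=\sum_{P=I\times J\in\cF}a_P\,r_I(x)r_J(y),\qquad\sum a_P^2\,\om(P)=1.$$
Fix such an $F$. Define the row and column constants of $\cF$ by
$$\lambda=\sup_JC(\{I:I\times J\in\cF\},\om^J),\qquad\mu=\sup_IC(\{J:I\times J\in\cF\},\om^I),$$
and set
$$\cA^2=\sum_I\sup_J|\pa_1F_{I\times J}|^21_{I\times J},\qquad\cB^2=\sum_J\sup_I|\pa_2F_{I\times J}|^21_{I\times J}.$$
Lemmas \ref{L1}(b) and \ref{L2}(a) give $1\le\lambda,\mu\la Q$, $\|\cA\|^2\ls\mu$ and $\|\cB\|^2\ls\lambda$.

A function of one variable with mean zero satisfies $\phi^2=\sum_I(|\pa\phi_I|^21_I+2\,\pa\phi_I\av\phi_Ir_I)$. Use this in $x$, and its polarization in $y$. With $S_1,S_2$ the square functions in the separate variables, we get
$$\|F\|^2=\|S_1F\|^2+\|S_2F\|^2-1+2\sum_P\om(P)c_P\big(\pa_1F_P\,\pa_2F_P+a_P\av F_P\big).$$
Here $S_1F\le\cA$ and $S_2F\le\cB$.

\begin{lemma}\label{cross}
$\sum_P\om(P)|c_P\,\pa_1F_P\,\pa_2F_P|\la Q^{1/2}\|\cA\|\,\|\cB\|$.
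\end{lemma}

\begin{proof}
For $P=I\times J$ let $U_P=\sum_{I'\supset I}|\pa_1F_{I'\times J}|^2$ and $Z_P=(\av{\cA^{2/p'}\om}_P/u_P)^{p'}$. Then $U_P\le\inf_P\cA^2\le Z_P$. On at least half of $P$ we have $Z_P\le(2M(\cA^{2/p'}\om)/\om)^{p'}$. Buckley's theorem in each variable bounds $M$ on $L^{p'}(\om^{1-p'})$ by $CQ^2$. So, with $\tau=Q^{-4}$, Lemma \ref{emb} gives
$$\sum_P\om(P)c_P^2(U_P+\tau Z_P)\la Q\|\cA\|^2 .$$
By Cauchy--Schwarz and Carleson's lemma in $x$, it remains to show that for all $I_0$ and $J$
\begin{equation}\label{row}
\sum_{I\subset I_0}\om(P)\frac{|\pa_1F_P|^2}{U_P+\tau Z_P}\ls L\,\om(I_0\times J).
\end{equation}
We omit the rectangles with $U_P=0$. Given $0<z<1$, let $P^*=I^*\times J$ be maximal subject to $I^*\subset I_0$ and $U_{P^*}\ge zZ_{P^*}$. On $P^*$ we have
$$\sum_{I\subset I^*}\frac{|\pa_1F_P|^2}{U_P}1_P\le1+\log\frac{\cA^2}{U_{P^*}}.$$
By Jensen's inequality the $\om$-average of the right side is at most $1+\log(1/z)$. Since $\frac U{U+\tau Z}\le\frac1\tau\int_0^\tau1_{\{U\ge zZ\}}dz$, we obtain \eqref{row} with the constant $2+\log(1/\tau)$.
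\end{proof}

Since $\lambda+\mu\la(Q\lambda\mu)^{1/2}$, we have shown that
\begin{equation}\label{expand}
\|F\|^2\la(Q\lambda\mu)^{1/2}+\mathcal N^{1/2},\qquad\mathcal N=\sum_{P\in\cF}\om(P)c_P^2\av F_P^2 .
\end{equation}

\begin{lemma}\label{two}
In general $B(\cF)\la Q+(Q\lambda\mu)^{1/2}$. If all members of $\cF$ are vertically short, then $B(\cF)\la(Q\lambda\mu)^{1/2}$.
\end{lemma}

\begin{proof}
Let $F^J(x)=\av{F(x,\cdot)}_J$, so that $S(F^J)(x)\le\cA(x,y)$ for $y\in J$. Lemma \ref{L3}, applied first in $x$ and then in $y$, gives $|\av F_P|\ls|F|+\cA+\cB$ on half of $P$. By Lemma \ref{emb}, $\mathcal N\la Q(\|F\|^2+\lambda+\mu)$, and \eqref{expand} yields the first assertion.

Now let $P=I\times J$ be vertically short, with $K$ as in the definition. Let $\Theta(x,\cdot)$ be given by Lemma \ref{L2}(b) for $F(x,\cdot)$ and $\om(x,\cdot)$. Then $\|\Theta\|^2\ls L\|S_2F\|^2\la\lambda$. Apply Lemma \ref{L3} on $I$ to $F^J-F^K$ and to $F^K$. It shows that each of $|\av F_P-\av F_{I\times K}|$ and $|\av F_{I\times K}|$ is at most $C(\Theta+\cA)$ on a proportion $\eta/2$ of $P$. Two applications of Lemma \ref{emb} give $\mathcal N\la Q(\lambda+\mu)$.
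\end{proof}

\subsection{The proof of the Bessel inequalities}

\begin{proof}[\textbf{Proof of Proposition \ref{main}}]
The constant $B$ is subadditive in $\cF$. By Lemma \ref{two} and symmetry, three facts suffice.

a) \emph{The rectangles split into $O(L)$ families with $\lambda\mu\la Q$.} For $P=I\times J$ let $z_P=\av{M(\om^J1_I)}_I/u_P\in[1,4Q]$. Consider the family where $z\le z_P<2z$. Lemma \ref{L1}(b) gives $\lambda\ls Lz$. By \eqref{basic} and the inequalities of Doob and Minkowski,
$$z\,u_P\le\frac{4Q}{|I|}\int_I\av{\om(x,\cdot)^{1/2}}_J^2\,dx\le4Q\,\av{(\om^I)^{1/2}}_J^2 .$$
Lemma \ref{L1}(a), Carleson's lemma and Doob's inequality now give $\mu\ls LQ/z$.

b) \emph{For vertically short rectangles, $\mu\ls L$.} Fix $I$ and $J_0$. Let $I\times J$ be vertically short, with $J\subset J_0$ and $K$ as in the definition. If $K\supset J_0$, flatness and \eqref{typ} give $u_{I\times J}\le e^{102L}u_{I\times J_0}$. These $J$ are handled by Lemma \ref{L1}(c).

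If $K\subsetneq J_0$, let $E\subset I\times J_0$ be the set whose section at $x$ is the set $E_{J_0}$ of the weight $\om(x,\cdot)$. It has density at least $\eta$ in $I\times J$, so $\om(I\times J)\ls Q\,\om(E\cap(I\times J))$ by \eqref{basic}. Apply Lemma \ref{L1}(b) on the maximal such $J$, and then Lemma \ref{L1}(d). These $J$ contribute at most $CLQ^3e^{-L}\om^I(J_0)$.

c) \emph{For $\cF_\theta$ we have $\lambda\la\theta$.} We may assume $\theta\le Q$. Fix $J$ and $I_0$. There are at most $\kappa+1$ choices for the second side $K$ of the rectangles $R$ in the definition of $\cF_\theta$, so fix $K$ as well. The averages of $\om^J$ and $h=\om^K$ differ by factors at most $e^L$. By Jensen's inequality, the first side of $R$ belongs to
$$\mathcal I=\{S:\av h_S\le\theta\av{h^{1/2}}_S^2\}.$$
Define stopping intervals as follows. Generation $0$ consists of the maximal members of $\mathcal I$ inside $I_0$. The successors of $S$ are the maximal $S'\in\mathcal I$ inside $S$ with $\av h_{S'}>4\theta\av h_S$.

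The union $E$ of the successors of $S$ has measure at most $|S|/(4\theta)$. By Cauchy--Schwarz, $\int_Eh^{1/2}\le\frac12(|S|h(S)/\theta)^{1/2}\le\frac12\int_Sh^{1/2}$, and then $h(S\setminus E)\ge h(S)/(4\theta)$. So generation $n$ has $\om^J$-measure at most $\min\{1,e^{2L}(1-\frac1{4\theta})^n\}\,\om^J(I_0)$. Hence $\sum_S\om^J(S)\ls\theta L\,\om^J(I_0)$.

Every interval $I\subset I_0$ that we have to count lies in some $S$, either a stopping interval or $I_0$ itself, with $\av{\om^J}_I\le e^{4L}\av{\om^J}_S$. Lemma \ref{L1}(c) completes the proof.
\end{proof}

For rectangles with sides at least $2^{-N}$, define $D\phi_P$ like $\pa_{12}\phi_P$, but with $r_I$ replaced by $1$ when $I$ is a leaf, and likewise for $J$. Define $D\phi_I$ in one variable in the same way. If $r$ is the sum of $r_I$ over the leaves, then $D\phi_P$ is the coefficient $\pa_{12}$ of $\phi\,(1+r(x))(1+r(y))$. Hence \eqref{B} \emph{also holds with $D$ in place of $\pa_{12}$}, with the constant $4B(\cF)$.

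\section{Proof of the $A_2$ theorem}\label{secA2}

\subsection{Sorting the rectangles}\label{sorting}
In this subsection $p\ge2$ is arbitrary. Let $[w]_{A_p}\le Q$ with $Q^b\ge2$, so that $[\si]_{A_p}\le[\si]_{A_{p'}}\le Q^b$. Let $L$ be a large multiple of $\kappa+\log Q$. We use the preceding sections with the parameters $(Q,L)$ for $w$, and $(Q^b,bL)$ for $\si$.

\begin{lemma}\label{dich}
\textup{(a)} Every interval $J$ is $20$-short for $w^I$ or for $\si^I$. The same holds for $w(x,\cdot)$ and $\si(x,\cdot)$.

\textup{(b)} The rectangle $I\times J$ is vertically short for $\om$ if $J$ is $10$-short for $\om(x,\cdot)$ for a proportion $2\eta$ of $x\in I$, or if $J$ is $10$-short for $\om^I$.
\end{lemma}

\begin{proof}
(a) Go up from $J$ to the first $K$ at which $\log\av{w^I}$ has changed by at least $21L$, or to $K=[0,1)$ if there is none. The oscillation on $[J,K]$ is at most $44L$. If the average has increased, or if $K=[0,1)$, then $J$ is $20$-short for $w^I$. Otherwise it is $20$-short for $\si^I$, because $0\le b\log\av{w^I}+\log\av{\si^I}\le bL$ on every interval. Slices are the case where $I$ is a leaf.

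(b) Under the first hypothesis each of the given $x$ has a chain $[J,K_x]$ that is flat and falling. Take for $K$ a median of the nested intervals $K_x$.

Under the second hypothesis let $[J,K_0]$ be the chain for $\om^I$. By \eqref{typ} it is falling for more than half of the slices. Let $K\subset K_0$ be the smallest interval such that $[J,K]$ is falling for at least half of them. If $K=J$ we are done. Otherwise let $K_1$ be the half of $K$ containing $J$. By \eqref{typ}, for at least a quarter of $x\in I$ the chain $[J,K_1]$ is not falling and $\om^J(x)\le e^{92L}\om^{K_1}(x)$. For these $x$, the oscillation is at most $94L$ on $[J,K_1]$, and at most $95L$ on $[J,K]$.
\end{proof}

Call both variables \emph{shifted} in \eqref{S} and \eqref{HH}, only the first in \eqref{PP}, and neither in \eqref{FP}. To each $R=I\times J$ we attach the following data.

If the first variable is shifted, let $X=I$ and choose $\om_v\in\{w,\si\}$ so that $J$ is $20$-short for $\om_v^I$. If it is not, choose $\om_v\in\{w,\si\}$ and $X\subset I$ with $|X|\ge|I|/2$ so that $J$ is $20$-short for $\om_v(x,\cdot)$ for all $x\in X$. Choose $\om_h$ and $Y\subset J$ symmetrically. Let $t_w$ be a median of $w$ on $X\times Y$, and let $t_\si=t_w^{-b}$. For $\om\in\{w,\si\}$ let $\theta_\om$ be the least power of $2$ exceeding $C_0\av\om_R/t_\om$, where $C_0$ is a large absolute constant. Then $\theta_\om\ge1$ and $\theta_w^b\theta_\si\ls Q^b$.

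The \emph{type} of $R$ is $(\om_v,\om_h,\theta_w,\theta_\si)$. There are $O(L^2)$ types, so we may restrict each model to the set $\cT$ of rectangles $R$ of one type. For $\om\in\{w,\si\}$, let $\cF(\om)$ be the following family, formed with the weight $\om$: it is $\cF_0$ if both $\om_v$ and $\om_h$ are $\om$, it is $\cF_{\theta_\om}$ if exactly one of them is, and it is the family of all rectangles otherwise. Let $B_\om$ be its constant in \eqref{B}. By Proposition \ref{main}, up to powers of $L$ the product $B_\si B_w^b$ is at most one of
$$Q^bQ^{b/2},\qquad Q^{b/2}Q^b,\qquad(Q^b\theta_\si)^{1/2}(Q\theta_w)^{b/2}.$$
In every case
\begin{equation}\label{gain}
B_\si B_w^b\la Q^{3b/2}.
\end{equation}

\begin{lemma}\label{good}
Let $R\in\cT$ and $\om\in\{w,\si\}$. There is $G_R\subset R$ with $|G_R|\ge|R|/10$ and the following property. Let $\bar P\subset R$ have the same side as $R$ in each shifted variable, and let $|\bar P\cap G_R|\ge2\eta|\bar P|$. If no variable is shifted, assume also $u_{\bar P}\le2^{20}u_R$. Then $\cF(\om)$ contains every $P\in\ch(\bar P)$ that has the same side as $\bar P$ in each unshifted variable.
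\end{lemma}

\begin{proof}
Let $G_R$ be the set of $(x,y)\in X\times Y$ such that $\om(x,y)\ge t_\om$ and all averages of $\om$ over
$$I'\times\{y\},\quad I'\times J,\quad\{x\}\times J',\quad I\times J'\qquad(x\in I'\subset I,\ y\in J'\subset J)$$
lie in $[e^{-L}u_R,2^{10}u_R]$. Here $L$ is the parameter attached to $\om$. By \eqref{typ} and the one-dimensional weak type inequality, $|G_R|\ge|R|/10$.

In all cases $u_{\bar P}\le2^{20}u_R$ and $\av{\om^{1/2}}_{\bar P}^2\ge4\eta^2t_\om$. So $u_{\bar P}\le\theta_\om\av{\om^{1/2}}_{\bar P}^2$.

It remains to show that $P=I'\times J'$ is vertically short when $\om=\om_v$; the other direction is symmetric. If the first variable is shifted, then $[J',J]$ has oscillation at most $2L$ for $\om^I$. This follows from \eqref{typ} if the second variable is shifted, and from the definition of $G_R$ if it is not. By \eqref{stable}, $J'$ is $16$-short for $\om^{I'}$. If the first variable is not shifted, the same reasoning shows that $J'$ is $18$-short for $\om(x,\cdot)$ for every $x$ in the projection of $\bar P\cap G_R$. In both cases Lemma \ref{dich}(b) applies.
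\end{proof}

\subsection{Recovering averages from Haar coefficients}
The paraproducts contain averages, which Proposition \ref{main} does not control. We recover them from the Haar coefficients of the smaller rectangles supplied by Lemma \ref{good}.

\begin{lemma}\label{hardy}
Let $\om$ be any weight on an interval $J$, and let $0\le\rho\le1$ with $\av\rho_J\ge c>0$. Let $\mathcal J$ consist of the $J'\subset J$ with $|J'|\ge2^{-N}$, $\av\rho_{J'}\ge c/2$ and $\av\om_{J'}\le4\av\om_J/c$. Then
$$|J|\frac{\av\phi_J^2}{\av\om_J}\le C_c\sum_{J'\in\mathcal J}|J'|\frac{|D\phi_{J'}|^2}{\av\om_{J'}}.$$
\end{lemma}

\begin{proof}
Let $E$ be the set of $y\in J$ such that every $J'\subset J$ containing $y$, down to the leaves, is in $\mathcal J$. The condition on $\rho$ leaves a set of measure at least $c|J|/2$, and the condition on $\om$ removes at most $c|J|/4$. So $|E|\ge c|J|/4$. Parseval's identity gives
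$$|E|\av\phi_J=\int_E\phi-\sum_{J'\in\mathcal J}|J'|\,\pa\phi_{J'}\,\pa(1_E)_{J'}.$$
Apply the inequalities of Cauchy--Schwarz and Bessel, and then the bound on $\av\om_{J'}$.
\end{proof}

\begin{lemma}\label{para}
Let $\om\in\{w,\si\}$. If no variable is shifted, then
\begin{equation}\label{E3}
\int\sup_{R\in\cT}\frac{\av\phi_R^2}{u_R}1_R\ls B_\om\int\frac{\phi^2}\om .
\end{equation}
If the second variable is not shifted, then
\begin{equation}\label{E1}
\sum_{I'}\int\sup_{J:\,I\times J\in\cT}\frac{|\pa_1\phi_{I'\times J}|^2}{u_{I'\times J}}1_{I'\times J}\ls B_\om\int\frac{\phi^2}\om .
\end{equation}
Here $I$ is the ancestor of $I'$ of a fixed order at most $\kappa$, and $I=I'$ if the first variable is not shifted. For an arbitrary weight $\om$, both inequalities hold with unrestricted suprema when $B_\om$ is the constant of the family of all rectangles.
\end{lemma}

\begin{proof}
We use a selection of C\'ordoba--Fefferman type \cite{CF}. List the rectangles of $\cT$ in decreasing order of $X_R=\av\phi_R^2/u_R$. Select $R$ if the part $G_R'$ of $G_R$ outside the previously selected rectangles has measure at least $|R|/20$. Each rejected rectangle is covered in proportion at least $1/20$ by earlier selected ones. The $L^2$ bound for $M$, applied at each level, gives
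$$\int\sup_RX_R1_R\ls\sum_{R\text{ selected}}|R|X_R .$$
For a selected $R$ apply Lemma \ref{hardy} in $x$, to the averages of $\phi$, $\om$ and $1_{G'_R}$ over $J$. Then apply it in $y$ to each coefficient obtained. This bounds $|R|X_R$ by $C\sum|P||D\phi_P|^2/u_P$, summed over the $P\subset R$ with $|P\cap G_R'|\ge|P|/80$ and $u_P\le2^{20}u_R$. These $P$ belong to $\cF(\om)$ by Lemma \ref{good}. Each occurs for at most $80$ rectangles $R$, since the sets $G_R'$ are disjoint. This proves \eqref{E3}.

For \eqref{E1}, fix $I'$. For $R=I\times J\in\cT$, the set of $y$ at which the section of $G_R$ has measure at least $|I|/20$ has measure at least $|J|/20$. Make the same selection among the intervals $J$, using these sets, and apply Lemma \ref{hardy} in $y$ with $c=1/40$. We obtain the coefficients $D\phi_{I'\times J'}$, each a bounded number of times, for intervals $J'\subset J$ such that $G_R$ has density at least $1/1600$ in $I\times J'$ and $u_{I'\times J'}\le160\,u_{I'\times J}$. Again $I'\times J'\in\cF(\om)$ by Lemma \ref{good}.

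For the last assertion take $G_R=R$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{A2}}]
Let $p=2$ and $\|f\|_{L^2(w)}=\|g\|_{L^2(\si)}=1$. We show that each model, restricted to $\cT$, is $\la(QB_wB_\si)^{1/2}$. By \eqref{gain} this is $\la Q^{5/4}$. Since $L$ is comparable to $\kappa+\log Q$, summing against $2^{-\delta\kappa}$ then proves the theorem. We always use the weight $\si$ with $f$ and the weight $w$ with $g$. By Lemma \ref{good} with $\bar P=R$, all rectangles carrying a coefficient $\pa_{12}$ belong to $\cF(w)\cap\cF(\si)$.

For \eqref{S}, Cauchy--Schwarz gives
$$\sum_{P\in\ch(R)}|P||\pa_{12}g_P|\le(\kappa+1)\,w(R)^{1/2}\Big(\sum_{P\in\ch(R)}|P|\frac{|\pa_{12}g_P|^2}{\av w_P}\Big)^{1/2},$$
and likewise for $f$. Now use $w(R)\si(R)\le Q|R|^2$ and \eqref{B}. Each $P$ lies in at most $(\kappa+1)^2$ of the families $\ch(R)$.

By \eqref{H1}, the second form in \eqref{FP} is at most
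$$CQ^{1/2}\int\Big(\sum_I\sup_{J:\,R\in\cT}\frac{|\pa_1f_R|^2}{\av\si_R}1_R\Big)^{1/2}\Big(\sum_J\sup_{I:\,R\in\cT}\frac{|\pa_2g_R|^2}{\av w_R}1_R\Big)^{1/2},$$
and \eqref{E1} and its symmetric version apply. The first form is treated in the same way, with \eqref{E3} for $f$ and \eqref{B} for $g$.

By Cauchy--Schwarz, the square of \eqref{PP} is at most
$$\Big(\sum_{R\in\cT}\sum_{I'}k^{I'}_J|I'||J|\frac{|\pa_1f_{I'\times J}|^2}{\av\si_{I'\times J}}\Big)\Big(\sum_{R\in\cT}\av w_R\av\si_R\sum_{I''}|I''||J|\frac{|\pa_{12}g_{I''\times J}|^2}{\av w_{I''\times J}}\Big),$$
where
$$k^{I'}_J=\sum_{I''}\frac{w(I''\times J)}{w(I\times J)}|e^{I'I''}_J|^2 .$$
The second factor is at most $QB_w$. By \eqref{E1} it suffices to show that $k^{I'}_J$ is $CL^2$-Carleson in $J$. Fix $J_0$ and $t\in2^{\mathbb Z}$. Let $J^*$ be maximal among the $J\subset J_0$ with $t\le\av w_{I\times J}<2t$. By Carleson's lemma and the weak type inequality, the intervals $J\subset J^*$ at this level contribute at most
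$$\frac1t\sum_{I''}\frac{|I''|}{|I|}\int_{J^*}\min\{M(w^{I''}1_{J^*}),2^{\kappa+1}t\}\ls\kappa|J^*|.$$
By \eqref{typ}, $|\log(w^I/t)|\le2L$ on half of $J^*$. So the lengths $|J^*|$, summed over all $t$, add up to at most $CL|J_0|$.
\end{proof}

\section{Proof of the $A_p$ estimate for the double Hilbert transform}\label{secAp}

By Theorem \ref{A2} we may assume $p>2$. Let $\kappa=2$, and keep the notation of \S\ref{sorting}. In this section $u_R=\av w_R$, the number $\ez>0$ is small and fixed, and constants may depend on $p$ and $\ez$. All auxiliary weights will have characteristic at most $CQ^2$, so the same $L$ serves for them. We use the inequality $[V^{1-\ez}w^\ez]_{A_p}\le[V]_{A_p}^{1-\ez}[w]_{A_p}^\ez$, which follows from H\"older's inequality.

\subsection{Localizing the weight to a set}

\begin{lemma}\label{local}
For every nonempty set $A$ there is a weight $V$ with
$$w1_A\le V\le w,\qquad[V]_{A_p}\la Q,\qquad\int V^{1+\ez}w^{-\ez}\ls w(A).$$
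\end{lemma}

\begin{proof}
Let $r=1+\ez$, and let $\Gamma$ be the norm of $M$ on $L^r(w^{-\ez})$. Iterating Buckley's theorem gives $\Gamma\ls Q^2$. Let $\mathcal Rh=\sum_{k\ge0}(2\Gamma)^{-k}M^kh$ be the Rubio de Francia majorant of $h\ge0$. It has at most twice the norm of $h$, and $[\mathcal Rh]_{A_p}\le2\Gamma$. The weight $V=\min\{\mathcal R(w1_A),w\}$ has the required properties once we show that $\Gamma\la Q$.

Let $h\ge0$ have norm $1$ in $L^r(w^{-\ez})$. Put $W=\mathcal Rh$ and $\om=W^{1-\ez}w^\ez$. Then $\av\om_R\le\av W_R^{1-\ez}u_R^\ez$ and $\int W^2/\om\ls1$. The unrestricted form of \eqref{E3} and Proposition \ref{main} give
\begin{equation}\label{boot}
\int\sup_R\av W_R^r\,u_R^{-\ez}1_R\la\Gamma^{1-\ez}Q^\ez .
\end{equation}

We need a dyadic form of Solyanik's estimate \cite{So}: if $E$ has density at most $\delta$ in each rectangle of a family, then it has density at most $2\sqrt\delta$ in their union $\Omega$. To see this, let $\Omega'$ be the union of the horizontal dyadic segments in $\Omega$ on which $E$ has density at most $\sqrt\delta$. Then $|E\cap\Omega'|\le\sqrt\delta\,|\Omega|$. The set $\Omega\setminus\Omega'$ has density at most $\sqrt\delta$ on each vertical section of each rectangle, so $|\Omega\setminus\Omega'|\le\sqrt\delta\,|\Omega|$.

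Let $\Omega_{kj}$ be the union of the rectangles with $2^k\le\av W_R^ru_R^{-\ez}<2^{k+1}$ and $2^j\le u_R<2^{j+1}$. The set $\{w<2^j/(Qt)\}$ has density at most $t^{-b}$ in each of them. For $\ez<b/2$ it follows that $\int_{\Omega_{kj}}w^{-\ez}\ls(Q2^{-j})^\ez|\Omega_{kj}|$. Hence
$$\int(MW)^rw^{-\ez}\ls Q^\ez\sum_{k,j}2^k|\Omega_{kj}|.$$
By \eqref{typ} and the $L^2$ bound for $M$, we have $|\Omega_{kj}|\ls|\Omega_{kj}\cap\{|\log(w/2^j)|\le2L\}|$. Thus $\sum_j|\Omega_{kj}|\ls L|\bigcup_j\Omega_{kj}|$. With \eqref{boot} we obtain $\Gamma^{1+\ez}\la\Gamma^{1-\ez}Q^{2\ez}$, that is, $\Gamma\la Q$.
\end{proof}

\subsection{An endpoint estimate}

\begin{lemma}\label{endp}
Let $A$ and $V$ be as in Lemma \ref{local}, and put $v_R=\av V_R$ and $a=1+2b$. If $|f|\le\si$, then
$$\sum_R|R|\,|\pa_{12}f_R|^2v_R^a\la Q^{a+2\ez}\,w(A).$$
\end{lemma}

\begin{proof}
Let $f(s,t)$ and $v(s,t)$ be the interpolants of $f$ and $V$ on $R$, and put $\alpha=v_s/v$, $\beta=v_t/v$, $c=v_{st}/v$. Direct differentiation gives
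\begin{align*}
(f_s^2v^a)_{tt}&\ge f_{st}^2v^a-Cf_s^2v^a\beta^2,\\
(f^2v^a\beta^2)_{ss}&\ge f_s^2v^a\beta^2-Cf^2v^a(c^2+\alpha^2\beta^2),\\
(f^2v^a)_{ss}&\ge f_s^2v^a-Cf^2v^a\alpha^2 .
\end{align*}
Integrate the first inequality and sum over $J$, using \eqref{green}. The boundary term at $[0,1)$ has a favorable sign, and a boundary term at the leaves remains. Now sum over $I$, using the second inequality for the error term and the third for the boundary term.

Put $\xi_R=v_R/u_R\le1$. Since $|f(s,t)|\le4\av\si_R\le4(Q/u_R)^b$ and $v\le4v_R$, we have $f^2v^a\ls Q^{2b}\xi_R^\ez\,v$. Since $v\ge(1-|s|)(1-|t|)v_R$, the integral $\iint vc^2$ and the corresponding terms at the leaves are at most $C|DV_R|^2/v_R$. Also $\iint v^a\ge v_R^a$. Therefore
\begin{equation}\label{cacc}
\sum_R|R|\,|\pa_{12}f_R|^2v_R^a\ls Q^{2b}\sum_R|R|\,\xi_R^\ez\Big(\frac{|DV_R|^2}{v_R}+\iint v\alpha^2\beta^2\Big).
\end{equation}
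The function $v\alpha^2=v_s^2/v$ is convex in $t$. With $R_\pm=I\times J_\pm$ this gives
$$\iint v\alpha^2\beta^2\le k_R\sum_\pm\frac{|\pa_1V_{R_\pm}|^2}{v_{R_\pm}},\qquad k_R=\int_{-1}^1\!\int\beta^2\,d\nu(t)\,ds .$$
The proof of \eqref{kP} shows that $k_R$ is $CL$-Carleson in $J$. By \eqref{basic} for $V$, we have $\xi_R\ls Q^2\xi_{R_\pm}$.

Let $\om=V^{1-\ez}w^\ez$. Then $[\om]_{A_p}\la Q$, $\xi_R^\ez/v_R\le1/\av\om_R$ and $\int V^2/\om\ls w(A)$. By Proposition \ref{main} and the unrestricted form of \eqref{E1}, the sum on the right of \eqref{cacc} is $\la Q^{1+2\ez}w(A)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{Ap}}]
We estimate \eqref{HH}, restricted to one type $\cT$, with $\|f\|_{L^p(w)}=\|g\|_{L^{p'}(\si)}=1$. Let $A_j=\{2^{j-1}w<|g|\le2^jw\}$, and discard the empty sets. Then $g=\sum2^jg_j$ with $|g_j|\le w1_{A_j}$, and $\sum2^{jp'}w(A_j)\ls1$. Let $V_j$ be given by Lemma \ref{local} for $A_j$, and put
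$$\xi_{j,R}=\frac{\av{V_j}_R}{u_R},\qquad s_0=1-\frac{2b}p=a\Big(1-\frac2p\Big),\qquad s=s_0+\ez<1 .$$
Apply Cauchy--Schwarz in $(j,R,R')$ with the weights $2^{j(2-p')}u_{R'}\xi_{j,R'}^s$. Since $u_{R'}\xi_{j,R'}^s\le4u_R\xi_{j,R}^s$, the square of the form is at most $C\,\Sigma_g\Sigma_f$, where
$$\Sigma_g=\sum_j2^{jp'}\!\!\sum_{P\in\cF(w)}\!|P|\frac{|\pa_{12}(g_j)_P|^2}{u_P^{1-s}\av{V_j}_P^s},\qquad\Sigma_f=\sum_{R\in\cF(\si)}\!|R|\,|\pa_{12}f_R|^2\,u_R\sum_j2^{j(2-p')}\xi_{j,R}^s .$$
Both $\int g_j^2/w$ and $\int g_j^2/V_j$ are at most $w(A_j)$. H\"older's inequality, together with \eqref{B} for $w$ and for $V_j$, gives
$$\Sigma_g\la B_w^{1-s}Q^s\le Q^{1+\ez}(B_w/Q)^{2b/p}.$$
Here we have replaced $B_w$ by $\max\{B_w,1\}$, which does not affect the proof of \eqref{gain}.

Let $m_R=\sum_j2^{jp'}\av{V_j}_R^a$. Since $\xi_{j,R}\le1$ and $s>s_0$, summing two geometric series gives
$$\sum_j2^{j(2-p')}\xi_{j,R}^s\ls\sup_j2^{j(2-p')}\xi_{j,R}^{s_0}\le u_R^{-s_0}m_R^{1-2/p}.$$
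Using $u_R^b\av\si_R\le Q^b$, we get
$$\Sigma_f\ls Q^{2b/p}\sum_{R\in\cF(\si)}|R|\,|\pa_{12}f_R|^2\av\si_R^{-2/p}m_R^{1-2/p}.$$
Consider the linear map $h\mapsto(\pa_{12}(h\si)_R)_{R\in\cF(\si)}$. From $L^2(\si)$ to $\ell^2(|R|/\av\si_R)$ its squared norm is at most $B_\si$. From $L^\infty$ to $\ell^2(|R|m_R)$ its squared norm is $\la Q^{a+2\ez}$, by Lemma \ref{endp}. Interpolation with change of measure \cite{SW}, applied to $h=f/\si$, yields
$$\Sigma_f\la Q^{2b/p}B_\si^{2/p}Q^{s_0+2\ez}=Q^{1+2\ez}B_\si^{2/p}.$$
By \eqref{gain} the form is therefore
$$\la Q^{1+2\ez}\big(B_\si B_w^bQ^{-b}\big)^{1/p}\la Q^{1+\frac b{2p}+2\ez}.$$
Since $\ez$ is arbitrarily small and $L\ls\log Q$, the theorem follows.
\end{proof}

\section{Sharpness of the exponents}\label{seclower}

We build a weight on a torus of high dimension and move it to the plane with lacunary frequencies, as in Bourgain's transference argument \cite{Bo}. Constants depend only on $p\ge2$.

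\subsection{One block}
Let $n$ be large, and put $\ell=\log n$, $\delta=1/(n\ell^2)$ and $Q=\lceil(n\ell)^{2(p-1)}\rceil$. On $\mathbb T=[-\frac12,\frac12)$ let
$$X(t)=n(1-n|t|)_+,\qquad Y(t)=(|t|+1/n)^{-1}\ge1 .$$
Then $\int X=1$ and $\int Y\ls\ell$. The uncentered maximal functions of $X$ and $Y$ are at most $CY$ and $C\ell Y$. On $\mathbb T^n$ define
$$\mu=\prod_iX(t_i),\qquad\Sigma=\sum_{i<j}Y(t_i)X(t_{i+1})\cdots X(t_{j-1})Y(t_j),\qquad\si_0=1+\delta\mu+\frac{\delta\,\Sigma}{(n\ell)^2}.$$
Call a product probability measure $\pi=\bigotimes\pi_i$ \emph{admissible} if there is an interval of indices, possibly empty, with these properties. Outside the interval, $\pi_i$ is Lebesgue measure. In its interior, $\pi_i$ is a point mass. At its endpoints, $\pi_i$ is the law of $\tau+\alpha U+\beta U'$ modulo $1$, with $U,U'$ independent and uniform on $[0,1]$.

An integral against a law of the last kind is at most twice the maximal function at any point of its support. So for $t\in\operatorname{supp}\pi$ we have $\int\mu\,d\pi\ls\Sigma(t)$, and each term of $\Sigma$ has integral at most $C\ell^2\Sigma(t)$. Hence
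\begin{equation}\label{A1}
\int\si_0\,d\pi\ls1+\delta\Sigma(t)\le(n\ell)^2\si_0(t),\qquad t\in\operatorname{supp}\pi .
\end{equation}
Also $\int\si_0\ls1$.

The set where all $|t_i|>1/n$ has measure tending to $e^{-2}$. On it $\Sigma=\sum_iY(t_i)Y(t_{i+1})$, a function with integral $O(1/\delta)$. So for a large constant $C_1$ the open set
$$O=\{t:\ |t_i|>1/n\text{ for all }i,\ \Sigma(t)<C_1/\delta\}$$
has measure between $1/10$ and $1/7$. Choose a continuous $\zeta:\mathbb T^n\to[0,1]$, even in each variable and vanishing off $O$, such that $A=\{\zeta=1\}$ has measure at least $(1-1/Q)|O|$. Put $m=\zeta/\int\zeta$. Then $m\le20$ and $\int_Am\ge1-1/Q$.

Let $T_0$ be the Fourier multiplier on $\mathbb T^n$ that kills constants and whose symbol at $k\ne0$ is the product of the signs of the first and last nonzero entries of $k$. Both $m$ and $\mu$ are even in each variable. So in $\int m\,T_0\mu$ the frequencies with at least two nonzero entries cancel, and
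$$\int m\,T_0\mu=\sum_i\int m\,(X(t_i)-1)=-n .$$
The function $\phi=\mu-1_{O^c}/|O^c|$ has mean zero and vanishes on $O$. Since $T_0$ is a contraction on $L^2$,
\begin{equation}\label{phi}
\Big|\int m\,T_0\phi\Big|\ge\frac n2,\qquad\int|\phi|^p\si_0^{1-p}\ls\delta^{1-p}.
\end{equation}

\subsection{Iteration}
Define continuous positive functions $W_j$ on $(\mathbb T^n)^j$ by $W_0=Q$ and
$$W_j(t,t')=(1-\zeta(t))\,\si_0(t)^{1-p}+m(t)\,W_{j-1}(t'),\qquad t\in\mathbb T^n .$$
Let $W=W_Q$. For $j\le Q$ we have $\int W_j\le2Q$. By convexity $W_j^{-b}\le\si_0+\zeta W_{j-1}^{-b}$, so $\int W_j^{-b}\ls1$. If $\Pi$ is the product of an admissible $\pi$ in $t$ and Lebesgue measure in $t'$, then
\begin{equation}\label{ApW}
\int W_j\,d\Pi\,\Big(\int W_j^{-b}d\Pi\Big)^{p-1}\ls\Big(\int\si_0^{1-p}d\pi+Q\,\pi(O)\Big)\Big(\int\si_0\,d\pi\Big)^{p-1}\ls Q .
\end{equation}
The last step uses \eqref{A1}, which also gives $\int\si_0\,d\pi\ls1$ when $\pi(O)>0$.

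Write $t^1,\dots,t^Q$ for the blocks of variables, and let
$$f=\sum_{j=1}^Q1_A(t^1)\cdots1_A(t^{j-1})\,\phi(t^j),\qquad g=\prod_{j=1}^Qm(t^j).$$
The terms of $f$ have disjoint supports, and on the $j$th support $W=m(t^1)\cdots m(t^{j-1})\si_0(t^j)^{1-p}$. Also $W\ge Qg$. Thus
$$\int|f|^pW\ls Q\delta^{1-p},\qquad\int g^{p'}W^{-b}\le Q^{-b}.$$
Let $\mathbf T$ be the multiplier whose symbol is that of $T_0$, evaluated at the last nonzero block of the frequency. Then $\int g\,\mathbf Tf=\sum_j(\int_Am)^{j-1}\int m\,T_0\phi$. By \eqref{phi},
\begin{equation}\label{ratio}
\frac{|\int g\,\mathbf Tf|}{\|f\|_{L^p(W)}\|g\|_{L^{p'}(W^{-b})}}\gtrsim Qn\delta^{1/p'}=Qn^{1/p}\ell^{-2/p'}\gtrsim\frac{Q^{\alpha(p)}}{(\log Q)^2}.
\end{equation}
By approximation, \eqref{ratio} also holds for some real trigonometric polynomials $f,g$ with $\int f=0$.

\subsection{Passing to the plane}

\begin{proof}[\textbf{Proof of Theorem \ref{lower}}]
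For a large integer $\Lambda$ substitute
$$t^j_i=\Lambda^{(j-1)n+i}\,x+\Lambda^{jn+1-i}\,y,\qquad1\le i\le n,\quad1\le j\le Q,$$
into $W,f,g$. Call the resulting functions on $\mathbb R^2$ $w_\Lambda,f_\Lambda,g_\Lambda$.

We claim that $\limsup_{\Lambda\to\infty}[w_\Lambda]_{A_p}\ls Q$. Take any sequence of rectangles $I_\Lambda\times J_\Lambda$. Pass to a subsequence along which the values of all $t^j_i$ at the lower left corner converge in $\mathbb T$, and
$$\Lambda^{(j-1)n+i}|I_\Lambda|\to\alpha^j_i,\qquad\Lambda^{jn+1-i}|J_\Lambda|\to\beta^j_i\qquad\text{in }[0,\infty].$$
Call a variable \emph{fast} if $\alpha^j_i+\beta^j_i=\infty$. By lacunarity, every character involving a fast variable has average tending to $0$. So in the limit the fast variables are uniform and independent of each other and of the rest.

Let $j$ be the last block containing a variable that is not fast, or $j=1$ if there is none. In all earlier blocks $\alpha=\beta=0$. In block $j$ the indices that are not fast form an interval. On this interval $\alpha^j_i$ vanishes except possibly at the right endpoint, and $\beta^j_i$ vanishes except possibly at the left endpoint. The limiting distribution is therefore a point mass in the earlier blocks, admissible in block $j$, and Lebesgue measure in the later blocks.

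On its support $W=c+c'W_{Q-j+1}$ with constants $c,c'\ge0$. Adding a nonnegative constant to a weight raises the product on the left of \eqref{ApW} by at most $1$. Since $W$ and $W^{-b}$ are continuous, the claim follows.

Let $\varphi\ne0$ be a real Schwartz function with Fourier support in $(-1,1)^2$. Consider a frequency of $f$ and its last nonzero block. For large $\Lambda$, the two integer coordinates of the corresponding frequency of $f_\Lambda$ have the signs of the last and first nonzero entries of that block. Hence $H_1H_2(f_\Lambda\varphi)=-(\mathbf Tf)_\Lambda\varphi$. Test this against $g_\Lambda\varphi$ and let $\Lambda\to\infty$. Equidistribution and \eqref{ratio} give
$$\liminf_{\Lambda\to\infty}\|H_1H_2\|_{L^p(w_\Lambda)\to L^p(w_\Lambda)}\gtrsim Q^{\alpha(p)}(\log Q)^{-2}.$$
The values of $Q$ for consecutive $n$ are comparable, so this proves the theorem for all large $Q$. For bounded $Q$ take $w=1$.
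\end{proof}

\end{document}
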